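\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}
\title{Periodic exotic diffeomorphisms of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct smooth involutions of closed, simply-connected, irreducible $4$-manifolds which are isotopic to the identity topologically but not smoothly. The obstruction is a mod $4$ refinement of Fang's vanishing theorem for Seiberg-Witten invariants.
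\end{abstract}
\maketitle

\section{Introduction}

Let $G=\{1,g\}$ be the group of order $2$, acting smoothly on a closed simply-connected $4$-manifold $X$ and trivially on its homology. By the theorem of B.~Perron and F.~Quinn \cite{Perron,Quinn} (see also \cite{GGHKP}), $g$ is topologically isotopic to the identity. Must it be smoothly isotopic to the identity? (A diffeomorphism which is isotopic to the identity topologically but not smoothly is called {\it exotic}.) This is the first case of the question whether a diffeomorphism of finite order can be exotic, that is, whether Nielsen realization ever holds for a nontrivial finite subgroup of the smooth Torelli group. We settle that question.

\begin{Theorem}\label{thm:main0}
There is a closed simply-connected smooth $4$-manifold with a smooth involution which is topologically, but not smoothly, isotopic to the identity.
\end{Theorem}

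Some notation is needed for the detailed statement. We write $\chi(X)$ and $\Sign(X)$ for the Euler number and the signature, $H^+(X)$ for a maximal positive definite subspace of $H^2(X;\R)$, and $b_+$ for its dimension. We call $X$ {\it irreducible} if every connected sum decomposition of $X$ has a homotopy sphere as one of its two summands. The fixed point set $X^G$ of our involutions will have two kinds of components.
\begin{itemize}
\item Isolated points, whose number is denoted by $p$.
\item Spheres of self-intersection $-2$, whose number is denoted by $q$.
\end{itemize}

Theorem~\ref{thm:main0} is contained in the following result.

\begin{Theorem}\label{thm:main}
For every even $n\geq4$ and every $m\geq1$, there is a smooth $4$-manifold $X=X_{n,m}$ with a smooth involution $g$ which has the following properties.
\begin{enumerate}
\item The manifold $X$ is irreducible and homeomorphic to
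$$(2n-1)\CP^2\#(10n-1)\overline{\CP}{}^2,$$
and different values of $m$ give non-diffeomorphic manifolds. The involution $g$ is topologically isotopic to the identity, and has the invariants in Table~\ref{tab}.
\begin{table}[h]
\caption{Invariants of the actions}\label{tab}
\begin{tabular}{c|c|c|c|c|c}
 & $\chi(X)$ & $\Sign(X)$ & $b_+$ & $p$ & $q$\\ \hline
general $n$ & $12n$ & $-8n$ & $2n-1$ & $4n$ & $4n$\\
$n=4$ & $48$ & $-32$ & $7$ & $16$ & $16$
\end{tabular}
\end{table}
\item The involution $g$ is not smoothly isotopic to the identity.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The first exotic diffeomorphisms were found by D.~Ruberman \cite{Ru98}. Examples on irreducible manifolds are due to D.~Baraglia and H.~Konno \cite{BK24}; see \cite{KLMM,YZ} for recent ones. P.~Kronheimer and T.~Mrowka \cite{KM} showed that the Dehn twist on $K3\#K3$ is an exotic mapping class of order $2$. That class contains no periodic map, since a simply-connected spin $4$-manifold with a homologically trivial smooth involution has signature zero \cite{Matumoto,Ru95}. The same fact is used in \cite{KPT} to show that certain homotopy coherent $\Z/2$-actions do not come from genuine ones. To our knowledge, no periodic exotic diffeomorphism of a closed simply-connected $4$-manifold was known.
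\end{Remark}

\begin{Remark}
The strategy comes from X.~Liu and N.~Nakamura \cite{LN}. They compute the $G$-index of the Dirac operator from the fixed point data, and apply the mod $p$ vanishing theorem of F.~Fang \cite{Fang} to show that a topological action cannot be smoothed. We use the same computation to show that a topological isotopy cannot be smoothed. Fang's inequalities make $G$ act freely on the moduli space, and the parity of the number of orbits obstructs a smooth isotopy (Theorem~\ref{thm:mod4}).
\end{Remark}

\begin{Remark}
The use of the bordism class of a moduli space over the circle is not new. It appears in \cite{KM}, and Baraglia \cite{Ba26} obtains $\Z/2$-valued invariants of diffeomorphisms from the families Bauer-Furuta invariant. Counts of orbits in moduli spaces are studied in \cite{Ba24}. What we add is the evaluation of the bordism class on an involution, together with examples where it is nonzero.
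\end{Remark}

\begin{Remark}
Part (1) starts from an elliptic surface with a double fiber, on which translation by a $2$-torsion section is homologically trivial. Automorphisms of this kind are known on Enriques surfaces \cite{MN}, and F.~Catanese, W.~Liu and M.~Sch\"utt \cite{CLS} found numerically trivial translations on elliptic surfaces with $p_g>0$. We then apply the knot surgery of R.~Fintushel and R.~Stern \cite{FS} to two tori which the involution exchanges.
\end{Remark}

\section{The proof of part (1)}

For a closed simply-connected $4$-manifold $Y$ with $b_+\geq2$, we write
$$\SW_Y=\sum_c\SW_Y(c)\,e^{c_1(c)},$$
where $c$ runs over the $\Spin^c$-structures. Homology classes are identified with their Poincar\'e duals. Let $K\subset S^3$ be a knot with exterior $E_K$ and symmetrized Alexander polynomial $\Delta_K$. For a torus $T\subset Y$ with trivial normal bundle, put
$$Y_K=(Y\setminus\nu T)\cup(S^1\times E_K),$$
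where the longitude of $K$ is glued to the meridian of $T$. Collapsing $E_K$ onto a solid torus gives a map $f\colon Y_K\to Y$, which is the identity outside the surgery region. We use the knot surgery theorem in the following form.

\begin{Theorem}[\cite{FS}, {\cite[Lecture 3]{FS6}}; see also \cite{Taubes}]\label{thm:FS}
Suppose that $Y\setminus T$ is simply-connected. Then $Y_K$ is simply-connected, $f^*$ is an isomorphism of cohomology rings, and under this isomorphism
$$\SW_{Y_K}=\SW_Y\cdot\Delta_K(e^{2[T]}).$$
\end{Theorem}

We first construct the surface on which the surgeries will be made. Put
$$A(t)=\prod_{j=1}^{2n}(t-4j).$$
Each critical point of $A$ is the maximum point of $|A|$ between two consecutive roots, and $|A|\geq2^{2n}$ at the midpoint of these roots. Hence $\pm2$ are not critical values, and $A^2-4$ has $4n$ simple roots.

Let $J\to\CP^1$ be the relatively minimal elliptic surface defined by
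$$y^2=x(x^2+A(t)x+1).$$
Its discriminant is $16(A^2-4)$, so it has $4n$ nodal fibers over $\C$. With $w=y/x$, the equation becomes
\begin{equation}\label{eq:J}
w^2=x+x^{-1}+A(t).
\end{equation}
Translation by the $2$-torsion section $(x,y)=(0,0)$ is the involution
$$g(t,x,w)=(t,x^{-1},-w).$$
Over $\C$, its fixed points are exactly the $4n$ nodes, where $x=\pm1$ and $w=0$. At each of them it acts on the tangent space by $-1$.

Near $t=\infty$, put $s=1/t$, $x'=s^{2n}x$ and $y'=s^{3n}y$. Then
$$y'^2=x'\bigl(x'^2+s^{2n}A(1/s)\,x'+s^{4n}\bigr).$$
Thus the fiber over $\infty$ is of type $I_{8n}$. The section $(0,0)$ passes through the node of this Weierstrass model, so it does not meet the identity component. By the Tate uniformization, after changing the coordinate $s$, the part of $J$ over a small punctured disk is
\begin{equation}\label{eq:Tate}
\{(s,z)\mid 0<|s|<\epsilon^2,\ z\in\C^*\}\big/(s,z)\sim(s,s^{8n}z),
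\end{equation}
and $g(s,z)=(s,s^{4n}z)$.

We replace the fiber over $\infty$ by a double fiber. (This is a logarithmic transformation; cf.\ \cite[Chapter V]{BHPV}.) Let $\mathcal T$ be the smooth surface obtained from $\{(\sigma,z)\mid0<|\sigma|<\epsilon,\ z\in\C^*\}$ by adding an infinite chain of rational curves over $\sigma=0$. It is covered by the charts $\{|u_jv_j|<\epsilon\}$, $j\in\Z$, where
$$u_j=z/\sigma^j,\qquad v_j=\sigma^{j+1}/z.$$
The map $\rho(\sigma,z)=(-\sigma,\sigma^{8n}z)$ extends to $\mathcal T$ and shifts the chain by $8n$ steps. It generates a free and properly discontinuous action. The function $s=\sigma^2$ makes $\mathcal T/\rho$ an elliptic fibration over a disk. Its central fiber has multiplicity $2$, and is supported on a cycle of $8n$ spheres of self-intersection $-2$.

Write $\sigma=e^{\pi i\tau}$. The formula
\begin{equation}\label{eq:glue}
(\sigma,z)\longmapsto\bigl(e^{2\pi i\tau},\ z\,e^{-4n\pi i\tau^2}\bigr)
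\end{equation}
defines an isomorphism from the complement of the central fiber in $\mathcal T/\rho$ to \eqref{eq:Tate}. Indeed, the right side is unchanged under $(\tau,z)\mapsto(\tau+1,\sigma^{8n}z)$, and its second entry is multiplied by $s^{-8n}$ under $\tau\mapsto\tau+2$. We glue $\mathcal T/\rho$ to $J|_\C$ by \eqref{eq:glue}, and call the resulting elliptic surface $\pi\colon Z\to\CP^1$. Let $F$ be its fiber class and $K_Z$ its canonical class.

\begin{Proposition}\label{prop:Z}
The surface $Z$ is simply-connected and K\"ahler, with $\chi(Z)=12n$, $\Sign(Z)=-8n$ and $b_+=2n-1$. Its basic classes are rational multiples of $F$, and $e^{-K_Z}$ has coefficient $\pm1$ in $\SW_Z$. The involution $g$ extends holomorphically to $Z$, has $p=q=4n$, and acts trivially on homology.
\end{Proposition}
\begin{proof}
The surface $Z$ is relatively minimal over $\CP^1$, has one multiple fiber, and has Euler number $4n+8n$. Such a surface is simply-connected \cite[Chapter II]{FM}, hence K\"ahler \cite{BHPV}, and $K_Z^2=0$ gives the signature. The statements on $\SW_Z$ hold for every minimal K\"ahler elliptic surface with $b_+\geq2$ \cite{FM2}.

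The map \eqref{eq:glue} is a translation on each fiber. Therefore $g$ is given on $\mathcal T/\rho$ by $(\sigma,z)\mapsto(\sigma,\sigma^{8n}z)$, which agrees modulo $\rho$ with $(\sigma,z)\mapsto(-\sigma,z)$. In the charts, the latter map is
$$(u_j,v_j)\longmapsto\bigl((-1)^ju_j,(-1)^{j+1}v_j\bigr).$$
So $g$ extends, and its fixed point set in the double fiber consists of every second sphere of the cycle. Thus $p=q=4n$, and $\chi(Z^G)=12n=\chi(Z)$. By the Lefschetz formula, the trace of $g$ on $H^2(Z)$ is $b_2(Z)$. An involution with this trace is the identity.
\end{proof}

Next we find the tori. On the annulus $7\leq|t-10|\leq9$ we have $|A|\geq25$. This annulus surrounds exactly four roots of $A$, so we can fix a branch of $\sqrt A$ on it. Over the annulus, if $|x|=1$, then \eqref{eq:J} shows that $w/\sqrt A$ is close to $1$ or to $-1$. For $7\leq r\leq9$, define
$$T_r=\bigl\{(t,x,w)\in Z\bigm| |t-10|=r,\ |x|=1,\ \re(w/\sqrt A)>0\bigr\},$$
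and put $T=T_8$. This is a torus, and $(t,x)$ are coordinates near it, so its normal bundle is trivial. The torus $gT$ is given by $\re(w/\sqrt A)<0$, and is disjoint from $T$. We have $[gT]=[T]$ by Proposition~\ref{prop:Z}, and clearly $F\cdot[T]=0$.

Take a thin tubular neighborhood $\nu T$, and let $Z^\circ$ be the closure of $Z\setminus(\nu T\cup g\nu T)$. Let $\alpha\subset\partial\nu T$ be the push-off of the circle $T\cap\{t=2\}$ in the direction of decreasing real $t$.

\begin{Lemma}\label{lem:tori}
\begin{enumerate}
\item There is an embedded sphere $S\subset Z$ with $F\cdot[S]=0$ which meets $T$ transversely in one point. In particular, $Z\setminus T$ and $Z\setminus gT$ are simply-connected.
\item The circle $\alpha$ is null-homotopic in $Z^\circ$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The polynomial $A$ is positive on $(16,20)$. Let $I\subset(16,20)$ be the closed interval on which $A\geq2$; it contains $18$ in its interior. Let $S$ be the set of real solutions of \eqref{eq:J} with $t\in I$ and $x<0$. Its equation is
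$$w^2+(|x|+|x|^{-1}-2)=A(t)-2.$$
The left side is a proper function of $(x,w)$ whose only critical point is a nondegenerate minimum with value $0$. The right side has simple zeros at the ends of $I$. Hence $S$ is a smooth sphere. It projects to an interval, so $F\cdot[S]=0$. It meets $T$ only at the point with $t=18$ and $x=-1$. In the coordinates $(t,x)$, the tangent plane of $S$ there is real and that of $T$ is purely imaginary, so the intersection is transverse. Thus the meridian of $T$, which normally generates $\pi_1(Z\setminus T)$, is trivial. This proves (1).

Since $A>2$ on $(-\infty,2]$, we can move $\alpha$ inside $Z^\circ$ along this ray, through circles with $|x|=1$, into a fiber close to $\infty$. The degree of $A$ is even, so $\sqrt A$ is single-valued for large $|t|$, and these circles continue to a family over the whole punctured neighborhood of $\infty$. Their class in the fiber is therefore invariant under the monodromy of \eqref{eq:Tate}. Hence it is a multiple of the class of $\{|z|=1\}$. The gluing \eqref{eq:glue} preserves this class, and the circle $\{|z|=1\}$ lies in the contractible chart $\{|u_0v_0|<\epsilon\}$ of $\mathcal T$. This proves (2).
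\end{proof}

Now let $K$ be the $(2,2m+1)$ torus knot. Replace $\nu T$ by $S^1\times E_K$, gluing the meridian of $K$ to $\alpha$ and its longitude to the meridian of $T$. Replace $g\nu T$ by a second copy of $S^1\times E_K$, using the same gluing followed by $g$. The result is $X=X_{n,m}$. The involution of $Z^\circ$ extends to $X$ by exchanging the two copies. Its fixed point set is unchanged, and the collapsing map $f\colon X\to Z$ can be taken to be equivariant.

Theorem~\ref{thm:FS} applies to the first surgery by Lemma~\ref{lem:tori}(1). Let $Z'$ be its result. The knot group is normally generated by the meridian of $K$, which is trivial in $\pi_1(Z^\circ)$ by Lemma~\ref{lem:tori}(2). So van Kampen's theorem identifies $\pi_1(Z'\setminus gT)$ with the quotient of $\pi_1(Z^\circ)$ by the meridian of $T$. This quotient is $\pi_1(Z\setminus gT)=1$, and Theorem~\ref{thm:FS} applies to the second surgery as well. Consequently $X$ is simply-connected, $f^*$ is an equivariant isomorphism, and
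\begin{equation}\label{eq:SW}
\SW_X=\SW_Z\cdot\Delta_K(e^{2[T]})^2=\SW_Z\cdot\sum_{j=-2m}^{2m}(-1)^j(2m+1-|j|)\,e^{2j[T]}.
\end{equation}
The basic classes of $Z$ are orthogonal to $[S]$, whereas $[T]\cdot[S]=\pm1$. Hence different values of $j$ contribute to different classes in \eqref{eq:SW}.

We can now check the statements of part (1). Table~\ref{tab} follows from Proposition~\ref{prop:Z}. The involution acts trivially on $H^*(X;\Z)$, so it is topologically isotopic to the identity \cite{Perron,Quinn,GGHKP}. It has fixed components of dimensions $0$ and $2$, which is impossible on a simply-connected spin manifold \cite{AB}. So the intersection form is odd, and Freedman's theorem \cite{Freedman} gives the homeomorphism type. The number of basic classes of $X$ is $4m+1$ times that of $Z$, so the smooth structure determines $m$.

Finally, suppose that $X=Y_1\#Y_2$. Since $\SW_X\neq0$, one summand, say $Y_2$, is negative definite. If $b_2(Y_2)>0$, Donaldson's theorem and the connected sum formula of \cite{KMT} give two basic classes of $X$ whose difference has square $-4$. But all basic classes lie in the isotropic subspace spanned by $F$ and $[T]$. Hence $Y_2$ is a homotopy sphere, and part (1) follows.

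\section{The proof of part (2)}

Let $Y$ be a closed simply-connected smooth $4$-manifold with an orientation-preserving smooth $G$-action, and let $c$ be a $\Spin^c$-structure to which the action has been lifted. We write the $G$-index of the Dirac operator as
$$\ind_GD=k_0\C_0+k_1\C_1,$$
where $g$ acts on $\C_j$ by $(-1)^j$. For the group of order $2$, Fang's theorem reads as follows.

\begin{Theorem}[\cite{Fang}]\label{thm:Fang}
Suppose that $b_+\geq2$, that $G$ acts trivially on $H^+(Y)$, and that $2k_j\leq b_+-1$ for $j=0,1$. Then $\SW_Y(c)$ is even.
\end{Theorem}

We need the following refinement.

\begin{Theorem}\label{thm:mod4}
In the situation of Theorem~\ref{thm:Fang}, suppose also that the expected dimension $2(k_0+k_1)-b_+-1$ is zero, and that $k_0$ and $k_1$ are even. If $g$ is smoothly isotopic to the identity, then
$$\SW_Y(c)\equiv0\mod4.$$
\end{Theorem}

Until the proof of this theorem is finished, we keep its hypotheses on $Y$, $c$ and the $G$-action. In particular, $\SW_Y(c)$ and $k_0+k_1$ are even, and $b_+\geq3$.

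Let $E\to B$ be a smooth family with fiber $Y$ over a compact manifold, with a fiberwise $\Spin^c$-structure which restricts to $c$. We recall the finite-dimensional approximation of the Seiberg-Witten equations \cite{BF,Szymik,BK22}. It is a {\it monopole map}
$$\varphi\colon(V\oplus U)^+\to(V'\oplus U\oplus H^+)^+,$$
that is, a fiberwise based $U(1)$-equivariant map between fiberwise one-point compactifications which restricts to the inclusion on $U$. Here $V$ and $V'$ are complex vector bundles over $B$ with $V-V'=\ind D$, on which $U(1)$ acts by scalars. The real vector bundles $U$ and $H^+$ have the trivial action, and $H^+$ has fiber $H^+(Y)$. Any two approximations for the same family are, after suspensions, the ends of a monopole map over $B\times[0,1]$.

Choose a nowhere vanishing section $\eta$ of $H^+$. The set $\varphi^{-1}(\eta)$ is compact and disjoint from $U$. Put
$$N=\bigl((V\setminus0)\times_BU\bigr)/U(1),$$
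and let $W\to N$ be the vector bundle with fiber $V'\oplus U\oplus H^+$ associated to this quotient. Then $\varphi-\eta$ defines a section of $W$ on an open subset of $N$, with compact zero set. After a small perturbation the zero set is a compact manifold $M$ of the same dimension as $B$, and
\begin{equation}\label{eq:normal}
TN|_M\cong TM\oplus W|_M.
\end{equation}
When $B$ is a point, the signed count of $M$ is $\pm\SW_Y(c)$ \cite{BF}.

Now let $B=S^1$, and assume that $H^+$ is orientable. After a suspension, we may assume that $U$ is orientable and that $a=\rank V$ and $a'=\rank V'$ are positive and even; this is possible since $a-a'=k_0+k_1$ is even. All four bundles are then trivial. Hence $N\cong S^1\times\CP^{a-1}\times\R^l$ for some $l$, and $W$ is the sum of $\mathcal O(1)^{\oplus a'}$ and a trivial bundle. In particular, $N$ and $W$ admit spin structures. A choice of these gives $M$ a spin structure by \eqref{eq:normal}. We define
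$$\varepsilon(E)=[M]\in\Omega_1^{\Spin}=\Z/2.$$
This is the parity of the number of circles in $M$ which have the non-bounding spin structure. It does not depend on orientations.

\begin{Lemma}\label{lem:inv}
The number $\varepsilon(E)$ depends only on the family and its fiberwise $\Spin^c$-structure. It vanishes if $E$ is smoothly trivial.
\end{Lemma}
\begin{proof}
The group $H^1(N;\Z/2)$ is pulled back from $S^1$. So a change of the spin structure on $N$ or on $W$ changes $[M]$ by the mod $2$ degree of $M\to S^1$. This degree is $\SW_Y(c)$ mod $2$, which is zero.

Any two choices of $\eta$ are homotopic because $b_+\geq3$. A homotopy of $\eta$, of the perturbation, or of the monopole map gives a spin bordism, by the same construction over $S^1\times[0,1]$. Consider a suspension by a complex bundle of even rank and an orientable real bundle. It adds one and the same spin vector bundle to $TN$ and to $W$, and the section is the identity in the new directions. Hence $M$ and its spin structure are unchanged for compatible choices. Suspensions of this kind suffice to compare two approximations satisfying our normalization, since we may always suspend both of them further. This proves the first statement.

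Let $E=S^1\times Y$. Since $H^2(S^1\times Y;\Z)=H^2(Y;\Z)$, the fiberwise $\Spin^c$-structure is pulled back from $Y$. We may therefore take all data to be constant, and all spin structures to be products. Then $M$ consists of an even number of circles with the same spin structure, and $\varepsilon(E)=0$.
\end{proof}

Let $G$ act on $S^1$ by the half turn. The mapping torus of $g$ is the family $E_g=S^1\times_GY\to S^1/G$. It inherits a fiberwise $\Spin^c$-structure from the $G$-action on $c$, and its bundle $H^+$ is trivial.

\begin{Lemma}\label{lem:g}
We have $\varepsilon(E_g)\equiv\SW_Y(c)/2\mod2$.
\end{Lemma}
\begin{proof}
Using a $G$-invariant metric, connection and finite-dimensional subspaces, we obtain a $G$-equivariant monopole map $\varphi$ for $Y$ itself, with $V-V'=\ind_GD$ \cite{Fang,Ba24}. The associated map $S^1\times_G\varphi$ is an approximation for $E_g$. Let $V_j$, $V'_j$ and $U_j$ denote the $(-1)^j$-eigenspaces of $g$. Since $k_0$ and $k_1$ are even, we can suspend so that all $V_j$ and $V'_j$ have positive even complex dimension. We also arrange that $\dim_\R U_1\equiv0\bmod4$. Let $W_0\to N_0$ be the $G$-vector bundle constructed from $\varphi$ as above. Its section $\varphi-\eta$ is equivariant, since $G$ acts trivially on $H^+(Y)$.

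The first step is Fang's dimension count. The fixed point set of $N_0$ is the union of the manifolds $((V_j\setminus0)\times U_0)/U(1)$ for $j=0,1$. Over the $j$-th of them, an equivariant section takes values in the subbundle with fiber $V'_j\oplus U_0\oplus H^+(Y)$. The dimension of the base minus the rank of this subbundle is $2k_j-1-b_+$, which is negative. So a small equivariant perturbation removes all zeros from the fixed point set. A further equivariant perturbation on the free part makes the section transverse. Its zero set $M_0$ is then a finite free $G$-set. The involution preserves the orientations of $N_0$ and $W_0$, so the two points of an orbit have the same sign. Thus
\begin{equation}\label{eq:orbits}
\#(M_0/G)\equiv\SW_Y(c)/2\mod2.
\end{equation}

The second step concerns spin structures. The manifold $N_0$ is simply-connected, so $N_0$ and $W_0$ have unique spin structures, and $g$ lifts to both. The square of each lift is a constant $\pm1$. It is $+1$ if the $(-1)$-eigenspace at some fixed point has real dimension divisible by $4$. At a point $[v,0]$ with $v\in V_0$, these eigenspaces are $V_1\oplus U_1$ for $TN_0$ and $V'_1\oplus U_1$ for $W_0$. Both dimensions are divisible by $4$. Hence $G$ acts on both spin structures.

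Give $S^1$ the non-bounding spin structure, which comes from the rotation-invariant framing. The half turn preserves this framing, so $G$ acts on this spin structure too. The product spin structures therefore descend to
$$N=S^1\times_GN_0\quad\text{and}\quad W=S^1\times_GW_0.$$
The zero set for $E_g$ is $M=S^1\times_GM_0$. It has one circle for each orbit $\{P,gP\}\subset M_0$, and this circle is the diffeomorphic image of $S^1\times\{P\}$. Along $S^1\times\{P\}$, the isomorphism \eqref{eq:normal} is given by the constant isomorphism $T_PN_0\cong(W_0)_P$. So every circle of $M$ has the non-bounding spin structure, and the lemma follows from \eqref{eq:orbits}.
\end{proof}

If $g$ is smoothly isotopic to the identity, then $E_g$ is smoothly trivial. Hence Lemmas~\ref{lem:inv} and~\ref{lem:g} prove Theorem~\ref{thm:mod4}.

It remains to find a $\Spin^c$-structure on $X$ to which Theorem~\ref{thm:mod4} applies. We obtain it by twisting with the following line bundle.

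\begin{Lemma}\label{lem:L}
For a suitable orientation of $T$, there is a $G$-equivariant complex line bundle $L$ on $Z$ with $c_1(L)=[T]$ which has the following property. It is trivial near $Z^G$, and $g$ acts on it by $-1$ at exactly eight isolated fixed points and by $+1$ on the rest of $Z^G$.
\end{Lemma}
\begin{proof}
Let $Q$ be the disk $|t-10|\leq9$. On the $3$-manifold $\pi^{-1}(\partial Q)$, consider the function
$$\psi=\frac{\re(w/\sqrt A)}{1+|w|^2}+i\,\frac{|x|^2-1}{|x|^2+1}.$$
It extends smoothly over $x=0$ and $x=\infty$, where $1/w$ is a coordinate on the fiber. It vanishes nowhere, and $\psi\circ g=-\psi$. The map $\psi/|\psi|$ to the circle has $1$ as a regular value, with preimage $T_9$.

Glue the trivial line bundles over $\pi^{-1}(Q)$ and over the closure of its complement, using $\psi$ as the transition function. The resulting bundle $L$ has $c_1(L)=\pm[T_9]=\pm[T]$. Let $g$ act on the first trivial bundle by $-1$ and on the second by $+1$. These actions are compatible because $\psi\circ g=-\psi$. The fixed points in $\pi^{-1}(Q)$ are the nodes over the roots of $A^2-4$ in $Q$. By Rouch\'e's theorem, $A-2$ and $A+2$ have four roots each in $Q$.
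\end{proof}

Let $c_0$ be the canonical $\Spin^c$-structure of $Z$, with its natural $G$-action. Then $c_1(c_0)=-K_Z$. Since $g$ is holomorphic and homologically trivial, the $G$-index for $c_0$ is
$$H^{0,0}(Z)-H^{0,1}(Z)+H^{0,2}(Z)=n\,\C_0.$$

We transfer $c_0$ to $X$. Since $K_Z\cdot[T]=0$, the restriction of $c_0$ to $\nu T$ comes from a spin structure. A spin structure on $\partial\nu T$ extends over $\nu T$ if and only if it is bounding on the meridian of $T$. The same condition characterizes those which extend over $S^1\times E_K$, because this curve bounds a Seifert surface. We extend $c_0|_{Z^\circ}$ over one copy of $S^1\times E_K$ in this way, and over the other copy by applying $g$. This gives a $G$-equivariant $\Spin^c$-structure $c_0'$ on $X$ which agrees with $c_0$ on $Z^\circ$ and has $c_1(c_0')=-f^*K_Z$. Put
$$c=c_0'\otimes f^*L^{\otimes(2m-1)}.$$
Then $c_1(c)$ corresponds to $-K_Z+2(2m-1)[T]$. Only the term $j=2m-1$ in \eqref{eq:SW} contributes to this class, so Proposition~\ref{prop:Z} gives
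\begin{equation}\label{eq:two}
\SW_X(c)=\pm2.
\end{equation}

We compute $k_0$ and $k_1$ for $c$ by the $G$-index theorem \cite{AS}. Since $c_1(c)^2=0$, the ordinary index is $-\Sign(X)/8=n$. The number $\ind_gD$ is a sum of local contributions from the components of $X^G=Z^G$. For $c_0$ this sum is $n$, and each isolated fixed point contributes $1/(1-(-1))^2=1/4$. As $2m-1$ is odd, passing from $c_0$ to $c$ changes the sign of the contribution at the eight points of Lemma~\ref{lem:L}, and changes nothing else. Therefore
\begin{align*}
\ind_1D&=k_0+k_1=n,\\
\ind_gD&=k_0-k_1=n-2\cdot8\cdot\tfrac14=n-4,
\end{align*}
which gives
$$k_0=n-2,\qquad k_1=2.$$
Since $n\geq4$ is even and $b_+=2n-1$, both numbers are even, both satisfy $2k_j\leq b_+-1$, and the expected dimension is zero. If $g$ were smoothly isotopic to the identity, Theorem~\ref{thm:mod4} would contradict \eqref{eq:two}. This proves part (2).

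\begin{Remark}
The invariant $\varepsilon$ takes values in $\Z/2$, and we do not know whether a diffeomorphism of odd order can be exotic. We also do not know whether the holomorphic involution of $Z$ is smoothly isotopic to the identity. The knot surgeries are essential to our argument, since they produce the basic class in \eqref{eq:two}.
\end{Remark}

\end{document}
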